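\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,pxfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\numberwithin{equation}{section}
\usepackage{hyperref}
\begin{document}
\title[A Demailly-type system and negative curvature on surfaces]{A Demailly-type system and negative holomorphic sectional curvature on projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every projective surface with ample cotangent bundle carries a Hermitian metric of negative holomorphic sectional curvature. More generally, a surface with $c_1^2>c_2$ carries such a metric if and only if all its curves satisfy a numerical inequality of Demailly. The proof uses a coupled system of Hermitian-Yang-Mills type, which we solve by the Leray-Schauder method.
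\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
A holomorphic vector bundle with a Griffiths positive Hermitian metric is ample, and Griffiths \cite{Gr} asked for the converse. It holds on curves (see \cite{CF}). Demailly \cite{D2} proposed to prove it in general by coupling a Hermitian-Yang-Mills equation to a scalar equation. Pingali \cite{Pi} solved Demailly's system for sums of ample line bundles on curves by degree theory, and Murakami \cite{Mu} treated all ample bundles on curves. Pingali also asked whether numerical conditions govern its range of solvability in higher dimensions. There are two obstacles already on surfaces. The system aims at dual Nakano positivity, which fails for the cotangent bundle of a ball quotient \cite{Pi}. Moreover, the conjecture itself has been disproved \cite{DX1,OA,LW}. One would still like to know which curvature conditions do follow from algebraic positivity, and whether such systems can produce them.

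For the cotangent bundle, the main geometric consequence of Griffiths positivity is negativity of the holomorphic sectional curvature. Kobayashi \cite{Ko} asked whether every compact hyperbolic manifold has a Hermitian metric with this property. Demailly \cite[\S 8]{D1} found an obstruction. For an irreducible curve $C\subset X$ with normalisation $n:\widetilde C\to X$, put
$$\tau(C)=2\,\mathrm{genus}(\widetilde C)-2-\sum_{p\in\widetilde C}(m_p-1),$$
where $m_p-1$ is the vanishing order of $dn$ at $p$. Negative holomorphic sectional curvature, even for a Finsler metric, forces $\tau(C)>0$, and some hyperbolic surfaces violate this. On the other side, negatively curved metrics have been built from special geometry, such as a fibration \cite{Che} or a well-chosen embedding \cite{Mo}. Our main result says that Demailly's obstruction is the only one for the surfaces with $c_1^2>c_2$, the class studied by Bogomolov \cite{B1} and McQuillan \cite{Mc}.

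\begin{theorem}\label{thm:main1}
Let $X$ be a smooth complex projective surface with $c_1^2>c_2$. Then $X$ has a smooth Hermitian metric of negative holomorphic sectional curvature if and only if $\tau(C)>0$ for every irreducible curve $C\subset X$.
\end{theorem}

Curvature always refers to the Chern connection. If $\Omega^1_X$ is ample, then $c_1^2-c_2$ is the degree of the ample tautological class on $\mathbb P(\Omega^1_X)$, and $\tau(C)$ is the degree of a quotient line bundle of $n^*\Omega^1_X$. Both are therefore positive.

\begin{corollary}\label{cor:ample}
Every smooth projective surface with ample cotangent bundle has a Hermitian metric of negative holomorphic sectional curvature.
\end{corollary}

By \cite{Br}, this applies to the general complete intersection surface of large multidegree in $\mathbb P^N$, $N\geq 4$. Theorem \ref{thm:main1} follows from a numerical description of a curvature threshold. When $K_X$ is ample, let $g_0$ be the K\"ahler-Einstein metric, with $\mathrm{Ric}(\omega_0)=-\omega_0$ and norm $|\cdot|_0$.

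\begin{theorem}\label{thm:main2}
Suppose that $K_X$ is ample and $a_X:=\frac{c_1^2-c_2}{2c_1^2}>0$. Let $a<a_X$. There is a Hermitian metric $g$ with
\begin{equation}\label{eq:goal}
R_g(v,\bar v,v,\bar v)<-a\,|v|_0^2\,|v|_g^2\qquad\text{for all } v\neq0
\end{equation}
if and only if $\tau(C)>a\,K_X\cdot C$ for every irreducible curve $C$.
\end{theorem}

We do not claim that the metric is K\"ahler. The method is two-dimensional, and we do not know whether the hypothesis $c_1^2>c_2$ can be weakened.

The system we use is the following one, for two conformally equivalent Hermitian metrics $g,h$ on $T_X$:
\begin{equation}\label{eq:system}
\begin{aligned}
\Lambda A_g&=\Lambda\big(\rho_g+N_h-\omega_h\,\mathrm{Id}\big),\\
\Lambda A_h&=\Lambda\big(\rho_g+N_h+(\omega_h-\tr\rho_g)\,\mathrm{Id}\big).
\end{aligned}
\end{equation}
Here $A_g=-\sqrt{-1}\,\Theta(T_X,g)$, and $\rho_g$ encodes a weighted family of directions in which the curvature is to be tested. The term $N_h$ comes from the identity of $T_X$, which is the tensor responsible for the ball quotient example. Unlike in Demailly's programme, a solution is negatively curved only on average, and the final metric is obtained by duality.

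The proof has four steps.
\begin{enumerate}
\item In Section \ref{sec:system} we bound the averaged curvature of a solution of \eqref{eq:system} in terms of $c_1^2-c_2$. This is a relative of Simpson's proof of the Miyaoka-Yau inequality \cite{Si} and of Miyaoka's orbibundle inequality \cite{Mi}.
\item In Section \ref{sec:estimates} we prove a priori estimates and solve the system. As in \cite{Pi}, we use Leray-Schauder theory. We also use a theorem of Wang, Yang and Yau \cite{WYY}.
\item In Section \ref{sec:weak} we combine the solutions into one singular metric of negative curvature. Duality arguments of this kind go back to \cite{HL,La}, and solving an equation adapted to the dual object is a device of Chiose \cite{Chi}. Du and Xie \cite{DX2} used jets to make Griffiths positivity a linear condition, and we do the same for \eqref{eq:goal}.
\item If no smooth metric exists, there is an obstructing measure. In Sections \ref{sec:obstructions} and \ref{sec:currents} we show that it lives on an algebraic curve. Section \ref{sec:conclusion} rules this out.
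\end{enumerate}

\section{The coupled system}\label{sec:system}
From now on $K_X$ is ample and $a_X>0$. Put $dV=\omega_0^2/2$, so that $\int_X dV=2\pi^2c_1^2$. Define $\Lambda$ by $\alpha\wedge\omega_0=(\Lambda\alpha)\,dV$, and let $\Delta=\Lambda\ddb$. For $\alpha=\sqrt{-1}\alpha_{j\bar k}dz^j\wedge d\bar z^k$ write $\alpha(v)=\alpha_{j\bar k}v^j\bar v^k$. For a function $u$ write $u_v=\del u(v)$ and $u_{v\bar v}=(\ddb u)(v)$. We set
$$Q_g(v)=g(A_g(v)v,v)=-R_g(v,\bar v,v,\bar v).$$
Note that $A_{e^ug}=A_g+\ddb u\,\mathrm{Id}$ and $\Lambda A_{g_0}=\mathrm{Id}$. We identify Hermitian forms with $g_0$-self-adjoint endomorphisms. If $\hat g=g/\tr g$ and $\del$ is the $(1,0)$-part of the connection of $g_0$, the formula for the Chern curvature gives
\begin{equation}\label{eq:logtr}
\Delta\log\tr g=|\hat g^{-1/2}\del\hat g|^2+\frac{\tr(g\,\Lambda A_g)}{\tr g}-1 .
\end{equation}

Fix finitely many smooth $(1,0)$-vector fields $v_i$ and smooth functions $w_i\geq0$. Let $\star v$ be the semipositive $(1,1)$-form with $\alpha\wedge\star v=\alpha(v)\,dV$ for all $\alpha$. Define endomorphism-valued $(1,1)$-forms by
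$$\rho_g=\sum_i w_i\,(\star v_i)\otimes g(\cdot,v_i)v_i,\qquad N_h(v)=h(\cdot,v)v .$$
We abbreviate $\gamma=\tr\rho_g$ and $\omega=\omega_h=\tr N_h$. Then $\Lambda N_h=h$ and $\Lambda\rho_g=\Pi g$, where $\Pi=\sum w_i|v_i|_0^2\,g_0(\cdot,v_i)v_i\geq 0$.

\begin{proposition}\label{prop:chern}
If $(g,h)$ solves \eqref{eq:system}, then
$$\sum_i\int_X w_i\big(Q_g(v_i)-a_X|v_i|_0^2|v_i|_g^2\big)\,dV\geq0 .$$
\end{proposition}
\begin{proof}
Let $\xi=\tr A_g$ and $\xi'=\frac12(\tr A_g+\tr A_h)$. Both represent $2\pi c_1(K_X)$. Taking traces in \eqref{eq:system} gives $\Lambda\xi=\Lambda(\gamma-\omega)$ and $\Lambda\xi'=\Lambda\omega$. Hence $\fint\Lambda\omega=2$ and $\fint\Lambda\gamma=4$, so
\begin{equation}\label{eq:mass}
\sum_i\int w_i|v_i|_0^2|v_i|_g^2\,dV=\int\gamma\wedge\omega_0=8\pi^2c_1^2 .
\end{equation}
Directly from the definitions,
\begin{gather*}
\tr(\rho_g\wedge\rho_g)=\sum_{i,j} w_iw_j|g(v_i,v_j)|^2\,{\star v_i}\wedge{\star v_j}\geq0,\\
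\tr(\rho_g\wedge N_h)=\gamma\wedge\omega,\qquad \tr(N_h\wedge N_h)=-\omega^2 .
\end{gather*}
Let $\Phi$ be the trace-free part of $\rho_g+N_h$. It follows that
\begin{equation}\label{eq:pointwise}
\tr(\Phi\wedge\Phi)+\tfrac12(\gamma-\omega)^2+\omega^2\geq0 .
\end{equation}
Let $A^0$ be the common trace-free part of $A_g$ and $A_h$. By \eqref{eq:system}, the real forms $\xi-\gamma+\omega$ and $\xi'-\omega$ and the self-adjoint form $A^0-\Phi$ are all $\omega_0$-primitive. Therefore
$$\tr\big((A^0-\Phi)^2\big)+\tfrac12(\xi-\gamma+\omega)^2+(\xi'-\omega)^2\leq0 .$$
Expanding and using \eqref{eq:pointwise},
\begin{equation}\label{eq:expanded}
\tr(A_g\wedge A_g)+\xi'\wedge\xi'\leq 2\tr(A_g\wedge\rho_g)+2\tr(A_h\wedge N_h).
\end{equation}
The left side has integral $4\pi^2(c_1^2-2c_2)+4\pi^2c_1^2$. If $\nabla$ is the Chern connection of $h$, then in local coordinates
$$\ddb\omega=\tr(A_h\wedge N_h)+|\nabla_1\del_2-\nabla_2\del_1|_h^2\ \sqrt{-1}dz^1\wedge d\bar z^1\wedge\sqrt{-1}dz^2\wedge d\bar z^2 .$$
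So the last term of \eqref{eq:expanded} has nonpositive integral, and
$$\sum_i\int w_iQ_g(v_i)\,dV=\int\tr(A_g\wedge\rho_g)\geq4\pi^2(c_1^2-c_2).$$
Compare with \eqref{eq:mass}.
\end{proof}

\section{A priori estimates}\label{sec:estimates}
We shall repeatedly use the following consequence of Green's formula: if $\Delta u\geq-1$, then $\sup u\leq\fint u+C$.

\begin{lemma}\label{lem:WYY}
For every positive-definite $P\in C^{0,1/2}$ there is a unique $C^{2,1/2}$ metric $G$ on $T_X$ with $\Lambda A_G+2=PG$. The $C^{2,1/2}$ norms of $G$ and $G^{-1}$ are bounded in terms of $\|P\|_{C^{0,1/2}}$ and $\|P^{-1}\|_{C^0}$, and $G\in C^2$ depends continuously on $P$.
\end{lemma}
\begin{proof}
By \cite[Theorem 1.1]{WYY}, if a bundle on a compact K\"ahler manifold has a metric with positive-definite mean curvature, then every smooth positive-definite Hermitian form is the mean curvature form of some metric. The bundle $\Omega^1_X\otimes K_X$ has such a metric, induced by $g_0$. Writing a metric on it as the dual of $G\otimes\det g_0$, we get the existence of $G$ for smooth $P$.

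Let $G,G'$ be $C^2$ solutions for $P,P'$. Suppose the largest eigenvalue of $G'^{-1}G$ attains its maximum $\lambda$ at $x$, with eigenvector $e$. Extend $e$ to a holomorphic section that is $G'$-parallel at $x$. The maximum principle for $\log(|e|_G^2/|e|_{G'}^2)$ gives $\lambda\, g_0(PG'e,G'e)\leq g_0(P'G'e,G'e)$ at $x$. This proves uniqueness. Comparison with the solution $g_0$ for $P=3$ bounds $G$ and $G^{-1}$, and hence $\Lambda A_G$. These three bounds give a $C^{1,1/2}$ bound by \cite[Proposition 1]{BS}, and the Schauder estimates give the $C^{2,1/2}$ bound. Existence for H\"older $P$ follows by approximation, and continuity follows from uniqueness.
\end{proof}

For $M>0$, let $\mathcal S_M$ be the set of pairs $(g,g')$ of smooth Hermitian metrics such that
\begin{equation}\label{eq:SM}
g'\leq g\leq Mg_0,\qquad \fint\tr g'=1,\qquad \Lambda A_{g'}\geq-2,
\end{equation}
and such that, for all $R>0$ and all measurable vector fields $e$ with $|e|_0\leq1$,
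\begin{equation}\label{eq:SM2}
\int |e|_g^2\,dV\leq \exp(R)\int|e|_{g'}^2\,dV+\frac MR .
\end{equation}
The last condition in \eqref{eq:SM} says that $\Delta|e|_{g'}^2\geq-2|e|_{g'}^2$ for all local holomorphic $e$. Thus $\mathcal S_M$ is convex.

\begin{proposition}\label{prop:existence}
If $\Pi>0$, then \eqref{eq:system} has a smooth solution $(g,h)$. A constant multiple of $g$ is the first member of a pair in $\mathcal S_M$, where $M$ depends only on $X$.
\end{proposition}
\begin{proof}
Given real functions $\alpha,\beta\in C^{0,1/2}$, apply Lemma \ref{lem:WYY} with $P=e^\alpha\Pi+e^\beta$, and put $g=e^\alpha G$, $h=e^\beta G$. Then $\Lambda A_G+2=\Lambda(\rho_g+N_h)$, and so $\fint\Lambda(\gamma+\omega)=6$. Define $\mathcal F(\alpha,\beta)=(\alpha',\beta')$ by
\begin{align*}
\Delta\alpha'&=-\Lambda\omega+\fint\Lambda\omega,&\fint\alpha'&=0,\\
\Delta\beta'&=\Lambda(\omega-\gamma)-\fint\Lambda(\omega-\gamma),&\fint\beta'&=\fint\beta+\fint\Lambda(\gamma-2\omega).
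\end{align*}
This is a continuous compact self-map of $C^{0,1/2}\times C^{0,1/2}$. At a fixed point, $\fint\Lambda\gamma=4$ and $\fint\Lambda\omega=2$, so $(g,h)$ solves \eqref{eq:system}. It is smooth by elliptic regularity. By the Leray-Schauder fixed point theorem, it suffices to bound the solutions of $(\alpha,\beta)=s\mathcal F(\alpha,\beta)$ for $0<s\leq1$. These satisfy
\begin{equation}\label{eq:path}
\begin{aligned}
\Lambda A_g&=\Pi g+h-s\tr h+O(1),\\
\Lambda A_h&=\Pi g+h+s\tr h-s\Lambda\gamma+O(1),
\end{aligned}
\end{equation}
where each $O(1)$ is a constant of absolute value at most $8$. Below, $C$ depends only on $X$, whereas $C'$ may also depend on $\Pi$.

Let $k=\sqrt{\det g\det h}$. Since $g$ and $h$ are proportional, $2k=\tr g\tr h-\tr(gh)$. By \eqref{eq:logtr} and \eqref{eq:path},
$$\Delta\log\tr g\geq-\frac{2k}{\tr g}-C,\qquad \Delta\log k\geq\Lambda\omega+(1-s)\Lambda\gamma-C\geq-C .$$
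For positive functions, $\Delta\log(u_1+u_2)\geq(u_1\Delta\log u_1+u_2\Delta\log u_2)/(u_1+u_2)$. Hence $\Delta\log(\tr g+k)\geq-C$. As $k\leq\tr g\tr h$ and $\fint\tr h\leq6$, we obtain
\begin{equation}\label{eq:sup}
\sup\log\tr g\leq\fint\log\tr g+\fint\log(1+\tr h)+C\leq\fint\log\tr g+C .
\end{equation}
Now $\fint\tr(\Pi g)\leq6$, so \eqref{eq:sup} gives $\tr g\leq C'$ and $\Lambda\gamma\leq C'$. Then \eqref{eq:logtr} and \eqref{eq:path} give $\Delta\log\tr h\geq\frac12\tr h-C'$, whence $\tr h\leq C'$. Thus $\Delta\alpha$ and $\Delta\beta$ are bounded, and $\alpha$ and $\beta-\fint\beta$ are bounded in $C^1$. Finally,
$$(1-s)\fint\beta=s\fint\Lambda(\gamma-2\omega)=s\fint\big(\tr(\Pi g)-2e^{\beta-\alpha}\tr g\big).$$
The right side is negative if $\fint\beta>C'$ and positive if $\fint\beta<-C'$. So $|\fint\beta|\leq C'$, and a solution exists.

For this solution put $g'=e^{\min\alpha}G\leq g$. Then $\Lambda A_{g'}\geq-2$. Since $\Delta\alpha\leq2$, we have $\fint(\alpha-\min\alpha)\leq C$. Together with \eqref{eq:sup} and Jensen's inequality, this gives $\sup\tr g\leq C\fint\tr g'$. Rescale $(g,g')$ so that $\fint\tr g'=1$. Then \eqref{eq:SM} holds. The set $\{\alpha-\min\alpha>R\}$ has volume at most $C/R$, which gives \eqref{eq:SM2}.
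\end{proof}

\section{A weak solution}\label{sec:weak}
Let $f:(\mathbb C,0)\to X$ be a holomorphic germ, with $v=f'(0)$ and $b=f''(0)$ in some coordinates. For a Hermitian form $g$, not necessarily positive, define a function of the $2$-jet of $f$ by
$$J(g)=\frac{\del^2}{\del\zeta\del\bar\zeta}\Big|_{\zeta=0}g(f',f')=g_{v\bar v}(v,v)+2\RE g_v(v,b)+g(b,b).$$
Put $J_a(g)=J(g)-a|v|_0^2\,g(v,v)$. These expressions are \emph{linear} in $g$. If $g$ is a metric and $b_g$ is the covariant derivative of $f'$ at $0$, then
\begin{gather}
J(g)=|b_g|_g^2+Q_g(v),\label{eq:JQ}\\
J(\varphi g)=\varphi J(g)+2\RE\big(\varphi_v\,g(v,b_g)\big)+\varphi_{v\bar v}|v|_g^2\label{eq:Leibniz}
\end{gather}
for every real function $\varphi$. Where $\varphi>0$, completing the square gives
\begin{equation}\label{eq:Jlower}
J(\varphi g)\geq\varphi\big(Q_g(v)+(\log\varphi)_{v\bar v}|v|_g^2\big).
\end{equation}

\begin{proposition}\label{prop:weak}
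There are a measurable Hermitian form $g$ and a function $\psi\in L^1(X)$ with $\Delta\psi\geq-C$ such that $e^\psi g_0\leq g\leq Mg_0$ almost everywhere, and $J_{a_X}(g)\geq0$ in the sense of distributions along every local smooth field of $2$-jets.
\end{proposition}
\begin{proof}
Let $\mathcal K$ be the closure of $\mathcal S_M$ in $L^2$. It is convex and weakly compact. Let $\cD$ be a finite family of smooth jet fields $(v_i,b_i)$ with smooth weights $w_i\geq0$, and put
$$\ell_{\cD}(g)=\sum_i\int w_i\,J_{a_X}(g)(v_i,b_i)\,dV .$$
After integration by parts, this is a continuous linear functional on $L^2$. If $\Pi>0$, then $\ell_{\cD}\geq0$ at some point of $\mathcal K$, by Propositions \ref{prop:chern} and \ref{prop:existence} and \eqref{eq:JQ}. The same follows for every $\cD$ by adding a family with $\Pi>0$ and letting its weights tend to zero.

The functionals $\ell_{\cD}$ form a convex cone. Any finite number of them are simultaneously nonnegative at some point of $\mathcal K$. Otherwise, separating the image of $\mathcal K$ from the closed positive orthant would give an element of the cone that is negative on $\mathcal K$. By compactness, some $(g,g')\in\mathcal K$ satisfies $\ell_{\cD}(g)\geq0$ for all $\cD$. It remains to bound $g$ from below.

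Choose $(g_j,g_j')\in\mathcal S_M$ converging to $(g,g')$ almost everywhere. The functions $\log\tr g'_j$ and $\log\det g'_j$ are uniformly bounded above, and their Laplacians are uniformly bounded below. As $\fint\tr g_j'=1$, the former are bounded in $L^1$, so $\tr g'>0$ almost everywhere. After passing to a subsequence, the latter either converge in $L^1$ or tend uniformly to $-\infty$. In the first case $\psi=\log\det g'-\log M$ works. We now exclude the second.

In that case $g'$ has rank one almost everywhere, so $\hat g'$ is an orthogonal projection. Letting $R\to\infty$ in \eqref{eq:SM2} shows that $\ker g=\ker g'$. Integrating \eqref{eq:logtr} gives $\del\hat g_j'=(\hat g_j')^{1/2}B_j$ with $B_j$ bounded in $L^2$. Hence $\hat g'\in W^{1,2}$ and $(1-\hat g')\del\hat g'=0$. Equivalently, the projection $p=1-\hat g'$ onto $\ker g$ satisfies $(1-p)\delb p=0$. By the regularity theorem of Uhlenbeck and Yau \cite{UY} for such projections, $\ker g$ agrees almost everywhere with a saturated coherent subsheaf of $T_X$. So $g=\kappa|\theta|^2$, where $\theta\in H^0(\Omega_X^1\otimes\mathcal N)$ has finitely many zeros and $\kappa$ is a singular metric on the line bundle $\mathcal N$.

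Work in a chart where $\theta\neq0$ and $\omega_0=\ddb\phi$. Let $u=2\RE q-a_X\phi$ with $q$ holomorphic, and let $v$ be a constant vector. On $\{\theta(v)\neq0\}$ choose $b$ so that the derivative of $\theta(f')$ equals $u_v\theta(v)$. Then $J_{a_X}(g)\geq0$ becomes
$$0\leq\kappa_{v\bar v}+2\RE(\kappa_v\overline{u_v})+\kappa|u_v|^2-a_X|v|_0^2\kappa=e^{-u}(e^u\kappa)_{v\bar v}.$$
Near each point this holds for an open set of $v$, so $\ddb(e^u\kappa)$ has measure coefficients. At each point the allowed $v$ are dense, so this matrix of measures is semipositive. Since $q$ is arbitrary, $\log\kappa-a_X\phi$ is plurisubharmonic. It extends across the zeros of $\theta$. Thus $\mathcal N^*$ has a singular metric with curvature at least $a_X\omega_0$, and is big. But $\mathcal N^*\subset\Omega^1_X$, and an invertible subsheaf of $\Omega^1_X$ has Iitaka dimension at most one \cite{B2}. This is a contradiction.
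\end{proof}

\section{Obstructions}\label{sec:obstructions}
The numbers $a$ for which \eqref{eq:goal} has a solution form an open interval $(-\infty,a_0)$. \emph{In this section we assume that $a_0<a_X$.}

Let $\Sigma$ be the compact space of $2$-jets with $|v|_0^4+|b_{g_0}|_0^2=1$. An \emph{obstruction} is a finite positive measure $\mu$ on $\Sigma\cap\{v\neq0\}$ such that
$$\int J_{a_0}(g)\,d\mu\leq0\qquad\text{for all smooth Hermitian forms } g\geq0 .$$
We use the same symbol for a subset of $X$ and its preimage in $\Sigma$.

\begin{lemma}\label{lem:obstruction}
A nonzero obstruction exists. The restriction of an obstruction to the complement of a curve is an obstruction.
\end{lemma}
\begin{proof}
Suppose $J_{a_0}(g)>0$ on $\Sigma$. The jets with $v=0$ show that $g$ is a metric, and then \eqref{eq:JQ} and homogeneity give \eqref{eq:goal} for $a_0$. This is impossible. By the Hahn-Banach theorem, some probability measure on $\Sigma$ annihilates every $J_{a_0}(g)$. On $\{v=0\}$ we have $J_{a_0}(g)=g(b,b)$. So the restriction of this measure to $\{v\neq0\}$ is an obstruction, and taking $g=g_0$ shows that it is nonzero.

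Let $\sigma$ be a section of a Hermitian line bundle defining a curve $Y$, and let $\varphi_j=(|\sigma|^2+e^{-j^2})^{1/j}$. These functions are uniformly bounded. They tend to $1$ in $C^2_{loc}(X\setminus Y)$ and to $0$ on $Y$. For a metric $g$, \eqref{eq:Jlower} gives $J_{a_0}(\varphi_jg)\geq-C\varphi_j$. Fatou's lemma yields $\int_{X\setminus Y}J_{a_0}(g)\,d\mu\leq0$, and the case $g\geq0$ follows by continuity.
\end{proof}

The next lemma lets us test an obstruction against metrics defined only away from a curve. Let $D$ be a curve with defining section $\sigma_D$, and let $t=\log|\sigma_D|^2\leq0$. Off $D$ we have $|t_{v\bar v}|\leq C_D|v|_0^2$.

\begin{lemma}\label{lem:cutoff}
Let $\mu$ be an obstruction, let $c,C_1>0$, and put $\delta=c/(2C_D)$. Let $L\geq1$, and let $g$ be a smooth metric on $\{t>-L-1\}$. Suppose that, at $\mu$-almost every jet over $\{t\geq-L\}$,
$$g\leq C_1g_0,\qquad Q_g(v)\geq(a_0+c)|v|_0^2|v|_g^2 .$$
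Then, with $C$ independent of $L$ and $g$,
$$\int_{\{t\geq1-L\}}e^{\delta t}|v|_0^2|v|_g^2\,d\mu\leq CLe^{-\delta L}.$$
\end{lemma}
\begin{proof}
Let $U=\{-L\leq t\leq1-L\}$ and $u=L^{-1}\log(e^t+e^{-L})$. Then $u$ is smooth on $X$, $|u|\leq1$, and $Lu_{v\bar v}\geq\frac16\mathbf 1_U|t_v|^2-C$. Testing $\mu$ against $e^ug_0$ and using \eqref{eq:Jlower}, we get
$$\int_U|t_v|^2|v|_0^2\,d\mu\leq CL .$$
Fix a smooth nondecreasing $\chi$ that vanishes exactly on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Put $\varphi=e^{\delta t}\chi(t+L)^2$. Then $\varphi g$ extends by zero to a smooth form on $X$. By \eqref{eq:Jlower},
$$J_{a_0}(\varphi g)\geq\frac c2\,\varphi\,|v|_0^2|v|_g^2-Ce^{-\delta L}\,\mathbf 1_U\,(|t_v|^2+1)|v|_0^2$$
$\mu$-almost everywhere. Now integrate.
\end{proof}

Let $\cH^2$ denote two-dimensional Hausdorff measure. We recall two facts about a finite measure $\nu$ and its upper density $\Theta^*(\nu,x)=\limsup_{r\to0}r^{-2}\nu(B(x,r))$ \cite[2.10.19]{Fe}. If $\Theta^*\geq\lambda$ on a Borel set $E$, then $\lambda\cH^2(E)\leq C\nu(X)$. If $\Theta^*\leq\lambda$ on $E$, where $\lambda>0$, then $\nu(E)\leq C\lambda\cH^2(E)$.

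\begin{proposition}\label{prop:finitearea}
Every obstruction is carried by a Borel set $S\subset X$ with $\cH^2(S)<\infty$.
\end{proposition}
\begin{proof}
Choose a finite morphism $X\to\mathbb P^2$. Let $D$ be the union of its ramification curve and the preimage of the line at infinity. The affine coordinates $z=(z_1,z_2)$ are local coordinates at every point of $X\setminus D$. Their derivatives up to order two and their inverse Jacobian grow at most like a power of $e^{-t}$. By the inverse function theorem there is therefore $m>0$ with the following property. For large $L$ and $\varepsilon=e^{-mL}$, each $x$ with $t(x)>-L-1$ has a neighbourhood that $z$ maps biholomorphically onto $B(z(x),2\varepsilon)$. On this neighbourhood the matrix of $g_0$ is constant up to a factor $1+o(1)$, uniformly as $L\to\infty$.

Take $g,\psi$ from Proposition \ref{prop:weak}. Let $g_L,\psi_L$ be their convolutions in the coordinates $z$ with a standard kernel of radius $\varepsilon$. For constant $(v,b)$ the operator $J$ has constant coefficients. Hence $J(g_L)\geq(a_X-o(1))|v|_0^2|v|_{g_L}^2$ for all jets over $\{t>-L-1\}$. By Jensen's inequality,
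$$\tfrac12e^{\psi_L}g_0\leq g_L\leq2Mg_0 .$$
By \eqref{eq:JQ}, Lemma \ref{lem:cutoff} applies to $g_L$ for large $L$, with $c=(a_X-a_0)/2$. Multiply its conclusion by $e^{\delta L/2}$ and sum over large integers $L$. We find that, for $\mu$-almost every jet over a point $x\notin D$,
\begin{equation}\label{eq:decay}
\psi_L(x)\leq-\delta L/2\qquad\text{for all large integers }L .
\end{equation}

Let $\nu=(\Delta\psi+C)\,dV\geq0$, and let $d$ be the distance on $X$. Green's formula gives $\psi(y)\geq-C-C\int d(y,y')^{-2}d\nu(y')$. Fix $x\notin D$. The convolution of $d(\cdot,y')^{-2}$ at $x$ is at most $C_x\varepsilon^{-2}$. It is at most $4d(x,y')^{-2}$ when $d(x,y')\geq C_x\varepsilon$. Thus, if $\Theta^*(\nu,x)<\infty$,
$$-\psi_L(x)\leq C\,\Theta^*(\nu,x)\,mL+o(L),$$
with $C$ independent of $x$. So \eqref{eq:decay} forces $\Theta^*(\nu,x)\geq\delta/(2Cm)$. The set of such points has finite $\cH^2$-measure. Let $S$ be its union with $D$.
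\end{proof}

\begin{proposition}\label{prop:current}
An obstruction gives no mass to the jets over a point. If a nonzero obstruction is carried by a Borel set $S$ with $\cH^2(S)<\infty$, then $S$ carries a nonzero positive $\del\delb$-closed $(1,1)$-current.
\end{proposition}
\begin{proof}
Let $\mu\neq0$ be an obstruction and $0<\epsilon<1$. Choose a metric $g$ satisfying \eqref{eq:goal} for $a_0-\epsilon$. Define a positive current by $\langle T_\epsilon,\alpha\rangle=\int\alpha(v)|v|_g^2\,d\mu$, and scale $g$ so that $m_\epsilon=T_\epsilon\wedge\omega_0$ has mass one. Since
\begin{equation}\label{eq:almost}
J_{a_0}(g)\geq|b_g|_g^2-\epsilon|v|_0^2|v|_g^2,
\end{equation}
we have $\int|b_g|_g^2\,d\mu\leq\epsilon$.

Let $d$ now be the chordal distance of a projective embedding. For $0<r<1$, the function $u=\log(d(x,\cdot)^2+r^2)$ satisfies
$$\ddb u\geq\big(C^{-1}r^{-2}\mathbf 1_{B(x,r)}-C\big)\omega_0,\qquad|u|+|\del u|\leq C\,d(x,\cdot)^{-1}.$$
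Here and below $C$ is independent of $x,r,\epsilon$. Testing $\mu$ against $e^{u/4}g$ and using \eqref{eq:Jlower} gives
\begin{equation}\label{eq:growth}
m_\epsilon(B(x,r))\leq Cr^{3/2}.
\end{equation}
This proves the first assertion.

The distribution $\varphi\mapsto-\int J_{a_0}(\varphi g)\,d\mu$ is positive, so it is a measure. Let $E$ be its sum with the push-forward of $J_{a_0}(g)\mu$ to $X$. Then $E(X)=0$, and $E\geq-\epsilon m_\epsilon$ by \eqref{eq:almost}. Hence $|E|(X)\leq2\epsilon$. By \eqref{eq:Leibniz},
$$\langle T_\epsilon,\ddb\varphi\rangle=-\int\varphi\,dE-2\RE\int\varphi_v\,g(v,b_g)\,d\mu .$$
By the Cauchy-Schwarz inequality, there is thus a positive measure $\lambda_\epsilon$ of mass at most $C\sqrt\epsilon$ such that
\begin{equation}\label{eq:almostclosed}
|\langle T_\epsilon,\ddb\varphi\rangle|\leq\int(|\varphi|+|\del\varphi|)\,d\lambda_\epsilon
\end{equation}
for all $\varphi$. Taking $\varphi=u$ gives
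$$r^{-2}m_\epsilon(B(x,r))\leq C+CI_\epsilon(x),\qquad I_\epsilon(x)=\int d(x,y)^{-1}d\lambda_\epsilon(y).$$
By \eqref{eq:growth} and Fubini's theorem, $\int I_\epsilon\,dm_\epsilon\leq C\sqrt\epsilon$. So $m_\epsilon\{I_\epsilon>1\}\to0$. The restriction of $m_\epsilon$ to $\{I_\epsilon\leq1\}$ is at most $C\cH^2|_S$, by the density bound. Let $T$ be a weak limit of $T_\epsilon$ along a sequence $\epsilon\to0$. It has mass one, it satisfies $T\wedge\omega_0\leq C\cH^2|_S$, and it is $\del\delb$-closed by \eqref{eq:almostclosed}.
\end{proof}

\section{Pluriharmonic currents on sets of finite area}\label{sec:currents}
The next statement is an analyticity theorem of the type proved by Dinh and Lawrence \cite{DL} for currents whose support has finite area. We give a proof because our set $S$ need not be closed.

\begin{proposition}\label{prop:analytic}
Let $T\neq0$ be a positive $\del\delb$-closed $(1,1)$-current on $X$, carried by a Borel set $S$ with $\cH^2(S)<\infty$. Then there is an irreducible curve $C$ with $\cH^2(C\setminus S)=0$.
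\end{proposition}
\begin{proof}
\emph{Step 1: rectifiability.} In a chart, the Euclidean trace measure of $T$ has a finite two-dimensional density at every point, namely the Lelong number \cite{Sk}. The density is positive almost everywhere for this measure, because $\cH^2(S)<\infty$. By Preiss's theorem \cite{Pr}, a measure with these properties is rectifiable. So at almost every point the dilates of $T$ converge to $T_0\,\cH^2|_W$, where $W$ is a real plane and $T_0\neq0$ is a constant semipositive matrix. This limit is $\del\delb$-closed. Hence $T_0$ annihilates the $(1,0)$-part of every covector conormal to $W$. It follows that $W$ is a complex line and $T_0$ is tangent to it.

Thus $T=\vartheta[S']$ with $\vartheta>0$, where $S'\subset S$ is rectifiable and has complex tangent planes. We shall show that the current $[S']$, of multiplicity one, is closed. King's theorem \cite{Ki} says that a closed positive rectifiable current with integer multiplicities is a holomorphic chain, so this will finish the proof.

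\emph{Step 2: slicing.} Embed $X$ in projective space and choose homogeneous coordinates $x_0,x_1,\dots$. By Fubini's theorem and Crofton's formula, for almost every unitary choice each ratio $z=x_j/x_l$, $j\neq l$, has the following properties. It is finite with $dz|_{S'}\neq0$ almost everywhere on $S'$, and $\int_{S'}z^*\omega_{\mathbb P^1}<\infty$. By symmetry, conjugation and a partition of unity, it suffices to prove for $z=x_1/x_0$ that
\begin{equation}\label{eq:closed}
\int_{S'}\delb\varphi\wedge dz=0\qquad\text{for all }\varphi\in C_c^\infty(X\setminus\{x_0=0\}).
\end{equation}
Up to a null set, $S'$ is a countable disjoint union of measurable pieces of $C^1$ graphs $z\mapsto y_i(z)$, whose differentials are complex-linear on these pieces. In what follows, $\sum$ is the sum over the points $y_i(z)$ of $S'$ above $z$, and $y'$ denotes $y_i'(z)$. By the area formula, the number $n(z)$ of these points is integrable on $\mathbb P^1$, and so is $\sum|y'|^2\,\sqrt{-1}dz\wedge d\bar z$. Norms are taken in the Fubini-Study metric.

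The function $\sum\vartheta$ is bounded. To see this, pair $T$ with the semipositive form $\ddb\log(|x_1-z_0x_0|^2+r^2|x_0|^2+\epsilon|x|^2)$. The result is independent of $z_0,r,\epsilon$. Letting $\epsilon\to0$, Fatou's lemma bounds the mean of $\sum\vartheta$ over every disc $\{|z-z_0|<r\}$ by a fixed constant.

\emph{Step 3: a Gram matrix.} Choose $k$ such that $\{n(z)\leq k\}$ has positive measure. Let $s$ be the column of sections of $\mathcal O(k+3)$ obtained by multiplying the monomials of degree $k$ by $x_0^3$. At a point of $S'$, let $p$ and $q$ be the values of $s$ and $\nabla_{y'}s$ in a unit frame. Put $\kappa=(k+3)|y'|^2$ and
$$F=\sum\vartheta\,pp^*,\quad\beta=\sum\vartheta\,pq^*,\quad E=\sum\vartheta\,(qq^*-\kappa\,pp^*),\quad V=\sum\kappa .$$
We regard $\beta$ as a $(0,1)$-form and $E,V$ as $(1,1)$-forms on $\mathbb P^1$. Then $F\in L^\infty$, $\beta\in L^2$ and $E,V\in L^1$. For $\chi\in C^\infty(\mathbb P^1)$, the factor $x_0^3$ makes $\chi(z)pp^*$ a $C^2$ function on $X$. Applying $\del\delb T=0$ to it gives
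\begin{equation}\label{eq:gram}
F_{z\bar z}=\beta_z+(\beta^*)_{\bar z}-E .
\end{equation}
Mollifying \eqref{eq:gram} and pairing it with the bounded mollified $F$, times a cutoff, shows that $F\in W^{1,2}$. The same argument gives $F_\varphi:=\sum\vartheta\varphi\,pp^*\in W^{1,2}$.

For $\eta>0$ put $H=(F+\eta)^{-1}$, $u_\eta=\log\det(F+\eta)$ and $B=H^{1/2}(F_{\bar z}-\beta)H^{1/2}$. As $H\in W^{1,2}\cap L^\infty$, we may test \eqref{eq:gram} against $\chi H$. Using $dH=-H\,dF\,H$, we get
$$(u_\eta)_{z\bar z}-2\RE(\tr B)_z=|B|^2+\tr\big(H(E-\beta^*H\beta)\big)=:R .$$
The Cauchy-Schwarz inequality gives $\beta^*H\beta\leq\sum\vartheta\,qq^*$, and $\vartheta\,p^*Hp\leq1$ at each point of the fibre. Therefore $R\geq|B|^2-V$. Since $\int_{\mathbb P^1}R=0$, both $\|B\|_{L^2}$ and $\|R\|_{L^1}$ are bounded independently of $\eta$. By elliptic estimates on $\mathbb P^1$, so is $\|du_\eta\|_{L^{3/2}}$.

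As $\eta\to0$, the functions $u_\eta/\log\eta$ converge boundedly to the corank of $F$, and their gradients tend to zero. So the corank is almost everywhere a constant $l$. Next, $u_\eta-l\log\eta$ decreases to $\log\det'F$, where $\det'$ is the product of the nonzero eigenvalues. The limit is finite almost everywhere, so Poincar\'e's inequality gives $\log\det'F\in W^{1,3/2}$.

\emph{Step 4: closedness.} Any $k+1$ distinct points impose independent conditions on forms of degree $k$. The constant rank of $F$ is at most $k$, by the choice of $k$. Hence for almost every $z$ we have $n(z)\leq k$, and the vectors $p$ above $z$ are independent. With $F^+$ the pseudo-inverse, this gives
$$f_\varphi(z):=\sum\varphi(y_i(z))=\tr(F^+F_\varphi).$$
On almost every horizontal or vertical line, $F$, $F_\varphi$ and $\log\det'F$ are locally absolutely continuous. On such a line $F$ has constant rank, so $f_\varphi$ is locally absolutely continuous as well. On the set of $z$ above which a given finite collection of pieces occurs, $f_\varphi$ agrees with the corresponding finite sum of $C^1$ functions. So its partial derivatives are almost everywhere those obtained term by term. They are bounded by $C\sum|y'|\in L^1_{loc}$. Thus $f_\varphi\in W^{1,1}(\mathbb C)$, and it has compact support. The identity $\int\delb f_\varphi\wedge dz=0$ is \eqref{eq:closed}.
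\end{proof}

\section{Conclusion of the proof}\label{sec:conclusion}
For an irreducible curve $C$, let $\mathcal L\subset n^*T_X$ be the line subbundle generated by $dn$. Its degree is $-\tau(C)$. So every metric $\ell$ on $\mathcal L$ satisfies
\begin{equation}\label{eq:degree}
\int_{\widetilde C}(A_\ell-a\,n^*\omega_0)=2\pi\big(\tau(C)-aK_X\cdot C\big).
\end{equation}
Curvature decreases in subbundles. Hence \eqref{eq:goal} implies $\tau(C)>aK_X\cdot C$. This proves necessity in Theorem \ref{thm:main2}. The same argument with $a=0$ does not involve $g_0$, and proves necessity in Theorem \ref{thm:main1}.

Conversely, let $a<a_X$ and assume that $\tau(C)>aK_X\cdot C$ for all $C$. Suppose that \eqref{eq:goal} has no solution. Then $a_0\leq a<a_X$. By Lemma \ref{lem:obstruction} and Proposition \ref{prop:finitearea}, there is a nonzero obstruction $\mu$ carried by a set $S$ with $\cH^2(S)<\infty$. The areas of curves are bounded below by a positive constant. So only finitely many irreducible curves $C$ satisfy $\cH^2(C\setminus S)=0$. Let $Y$ be their union. The restriction of $\mu$ to $X\setminus Y$ is an obstruction carried by $S\setminus Y$. If it were nonzero, Propositions \ref{prop:current} and \ref{prop:analytic} would produce a further such curve. Thus $\mu$ is carried by $Y$.

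Let $C$ be a component of $Y$. By \eqref{eq:degree}, we can choose $\ell$ such that $A_\ell-a_0n^*\omega_0$ is a positive area form. Give $n^*T_X$ the metric $\ell\oplus Rg_0$ with respect to the smooth splitting $\mathcal L\oplus\mathcal L^\perp$ defined by $g_0$. The second fundamental form of $\mathcal L$ then has squared norm $O(1/R)$. Fix $R$ large, and do this for each component.

Let $D$ be a curve containing the singular points of $Y$ and no component of $Y$. We have obtained a metric $\tilde g\leq C_1g_0$ on $T_X|_{Y\setminus D}$. Extend it smoothly to $X\setminus D$. For some $c>0$ it satisfies
$$Q_{\tilde g}(v)\geq(a_0+2c)|v|_0^2|v|_{\tilde g}^2\qquad\text{for all $v$ tangent to }Y\setminus D .$$
Let $\sigma$ define the reduced curve $Y$, and put $g_L=\exp(R_L|\sigma|^2)\tilde g$. At points of $Y\setminus D$ we have
$$g_L=\tilde g,\qquad Q_{g_L}(v)=Q_{\tilde g}(v)+R_L|d\sigma(v)|^2|v|_{\tilde g}^2 .$$
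By compactness we can choose $R_L$ so large that $Q_{g_L}(v)\geq(a_0+c)|v|_0^2|v|_{g_L}^2$ for \emph{all} vectors $v$ at points of $Y\cap\{t\geq-L\}$. Apply Lemma \ref{lem:cutoff} to $g_L$ and let $L\to\infty$. We obtain
$$\int_{Y\setminus D}e^{\delta t}|v|_0^2|v|_{\tilde g}^2\,d\mu=0 .$$
So $\mu$ is carried by the finite set $Y\cap D$. This contradicts Proposition \ref{prop:current}, and Theorem \ref{thm:main2} is proved.

Finally, let $X$ be any smooth projective surface with $c_1^2>c_2$ and $\tau(C)>0$ for all $C$. It has no rational curves, so $K_X$ is nef and $c_2\geq0$. Hence $K_X^2>0$, and $X$ is minimal of general type. As there are no $(-2)$-curves, $K_X$ is ample. Theorem \ref{thm:main2} with $a=0$ now gives Theorem \ref{thm:main1}.\qed

\end{document}
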